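\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ly}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\tO}{\widetilde O}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{Reducibility and continuity of the spectrum for quasiperiodic
Schr\"odinger operators with H\"older potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix a $\gamma$-H\"older sampling function with $\gamma>1/2$. We prove that
for almost every frequency and energy the Schr\"odinger cocycle either has
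positive Lyapunov exponent or is continuously conjugate to a constant
rotation. This extends the Avila--Krikorian dichotomy to potentials that need
not have even one derivative. It follows that for almost every frequency the
spectra of the periodic approximants converge to the spectrum, with no
assumption on the Lyapunov exponent, and that Last's intersection spectrum
conjecture holds when $\gamma>2/3$. We also show that every small potential
with $\gamma>1/2$ has absolutely continuous spectrum for most frequencies.
\end{abstract}

\section{Introduction}
A real function $f$ on $\T=\R/\Z$ defines the operators
\begin{equation}\label{H}
(H_{\omega,\theta}\psi)(n)=\psi(n+1)+\psi(n-1)+f(\theta+n\omega)\psi(n)
\end{equation}
on $\ell^2(\Z)$. Write $S(\omega,\theta)$ for the spectrum, and put
$S(\omega)=\bigcup_\theta S(\omega,\theta)$ and
$S_-(\omega)=\bigcap_\theta S(\omega,\theta)$. We ask what these sets, taken
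at the continued fraction approximants $p_k/q_k$ of an irrational $\omega$,
say about $H_{\omega,\theta}$ when $f$ is rough. Throughout, $|\cdot|$ is
Lebesgue measure, and $B_k\to B$ means that $\chi_{B_k}\to\chi_B$ almost
everywhere.

The question grew out of work on the Aubry--Andr\'e formula
\cite{AMS,L,JK}. One expects $S(p_k/q_k)$ to converge to the spectrum. One
also expects $S_-(p_k/q_k)$ to converge to the absolutely continuous spectrum,
which is Last's intersection spectrum conjecture. For analytic $f$ both
statements, along a subsequence, are due to Jitomirskaya and Marx \cite{JMx};
see also \cite{Sh} and the recent \cite{JLS}. They have been extended to Gevrey
classes \cite{CGYZ} and to potentials with sufficiently many derivatives
\cite{Z1,Z2}. Jitomirskaya and Mavi \cite{JM} went much lower, to $C^\gamma$
with $\gamma>1/2$, but for typical frequencies only at energies with positive
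Lyapunov exponent. They asked how much regularity is needed without that
restriction, both for the spectrum and for Last's conjecture, and expected the
answer to be more than $1/2$.

The difficulty is that the structure of the cocycle at zero exponent has been
understood only for smooth $f$. There Avila and Krikorian \cite{AK} proved
that, for almost every frequency and energy, zero exponent forces
reducibility. Their theorem was extended in \cite{FK,AFK,CGYZ,AF}. These proofs
use a Lipschitz bound to renormalize, and many more derivatives to finish.
Some regularity is necessary, since a generic continuous $f$ has no absolutely
continuous spectrum \cite{AD}. Below $C^1$, the closest result we know is the
perturbative theory of Wang and You \cite{WY}. It covers small potentials whose
Fourier coefficients decay exponentially in an adapted length, such as
Weierstrass functions, but not a whole H\"older class.

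We show that once $f$ is fixed and a null set of frequencies is discarded,
$\gamma>1/2$ is enough, at any coupling. Let
\[
A(\theta)=\begin{pmatrix}E-f(\theta)&-1\\1&0\end{pmatrix},\qquad
A_n(\theta)=A_n(\theta,\omega)=A(\theta+(n-1)\omega)\cdots A(\theta),
\]
and let $\ly(\omega,E)=\lim\frac1n\int\log\|A_n\|\,d\theta$ be the Lyapunov
exponent. By Kotani theory, $Z(\omega)=\{E:\ly(\omega,E)=0\}\subset S(\omega)$
is an essential support of the absolutely continuous spectrum. We call
$(\omega,E)$ \emph{reducible} if there is a continuous $B:\T\to SL_2(\R)$ such
that $B(\theta+\omega)^{-1}A(\theta)B(\theta)$ is a constant rotation.

\begin{theorem}\label{main}
Let $f\in C^\gamma(\T)$, $\gamma>1/2$. For almost every $\omega$:
\begin{enumerate}
\item $S(p_k/q_k)\to S(\omega)$, and in particular
$|S(p_k/q_k)|\to|S(\omega)|$;
\item $S(p_k/q_k,\theta)\to Z(\omega)$ for almost every $\theta$;
\item if $\gamma>2/3$, then $S_-(p_k/q_k)\to Z(\omega)$.
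\end{enumerate}
\end{theorem}

This rests on the following dichotomy, which is our main result.

\begin{theorem}\label{dich}
Let $f\in C^\gamma(\T)$, $\gamma>1/2$. For almost every $\omega$ and almost
every $E$, either $\ly(\omega,E)>0$ or $(\omega,E)$ is reducible.
\end{theorem}

The second alternative does occur, throughout a ball of $C^\gamma$.

\begin{theorem}\label{small}
Let $\gamma>1/2$. The measure of the set of $(\omega,E)\in\T\times[-2,2]$ that
are not reducible tends to zero as $\|f\|_{C^\gamma}\to0$. In particular, if
$\|f\|_{C^\gamma}$ is small enough, then $|Z(\omega)|>4-\epsilon$ for all
$\omega$ outside a set of measure $\epsilon$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Theorem~\ref{main} holds along the full sequence of approximants.
\item By Theorem~\ref{dich}, for almost every $\omega$ and almost every
$E\in Z(\omega)$, all solutions of $H_{\omega,\theta}\psi=E\psi$ are bounded,
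for every $\theta$. This is the Schr\"odinger conjecture, which is false for
general ergodic potentials \cite{A}.
\item The excluded frequencies depend on $f$ and are not described by an
arithmetic condition.
\item We do not prove that $1/2$ and $2/3$ are optimal. The first is
Bernstein's threshold for $\sum|\hat f(n)|<\infty$, and this sum is the total
gap length in first order perturbation theory. The second may be an artifact
of the method.
\end{enumerate}
\end{remark}

Here is the idea. The part of $f$ of frequency $m$ has size $m^{-\gamma}$, so
the triangle inequality lets us ignore it for only $m^\gamma$ steps, while
renormalization needs more than $m$. But $\theta+j\omega$ and
$\theta+j'\omega$ are independent when $(\theta,\omega)$ is random. This
suggests square root cancellation, and hence $m^{2\gamma}$ steps. The obstacle
is that the transfer matrices multiplying these terms depend on
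$(\theta,\omega)$ too. We overcome it by an induction in which cancellation at
one length gives analytic control at the next, and analytic control gives
cancellation again. Removing frequencies by an essentially independent
variable $\theta+j\omega$ is familiar from localization theory \cite{BG}.

Section~\ref{cf} states a more detailed theorem. Sections~\ref{upper} and
\ref{pert} give an a priori bound on the cocycle and a perturbation lemma.
The averaging is done in Section~\ref{avg}. Theorems~\ref{dich} and
\ref{small} are proved in Section~\ref{red}, and Theorem~\ref{main} in
Section~\ref{conv}.

\section{Continued fraction approximants}\label{cf}
We may assume $\gamma<1$. Put $\sigma=\gamma-\frac12$ and fix
$0<\beta\le\sigma/200$. If $\gamma>2/3$, we also require
$\beta\le(\gamma-\frac23)/20$. Put $\delta=\beta/20$. Finally, $\tau>0$ is so
small in terms of $\beta$ that every multiple $C\tau$ occurring in an exponent
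is less than $\delta/100$.

Unless stated otherwise, constants depend only on $\gamma$, $\beta$ and an
upper bound for $\|f\|_{C^\gamma}$, and constants in exponents depend only on
$\beta$. Energies lie in a fixed compact interval containing all the spectra.
A dyadic number is a power of two. We write $A_n^v$ for the cocycle with
sampling function $v$, and $J$ for the generator of $SO(2)$. Recall that
$\|A^{-1}\|=\|A\|$ on $SL_2(\mathbb C)$.

The numbers $a_k=q_k\omega-p_k$ alternate in sign, decrease in modulus, and
satisfy
\[
\tfrac1{2q_{k+1}}<|a_k|<\tfrac1{q_{k+1}},\qquad |q_{k+1}a_k-q_ka_{k+1}|=1 .
\]
Also $q_{k+2}\ge2q_k$ and $|\{\omega:q_{k+1}>tq_k\}|\le C/t$. Given
$\theta_*$, every $\theta\in\T$ can be written as
\begin{equation}\label{cover}
\theta=\theta_*+x+j\omega,\qquad 0\le j<q_k,\quad |x|\le2/q_k .
\end{equation}

The next lemma replaces the usual Diophantine condition on the rotation
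number.

\begin{lemma}\label{weak}
Let $A=A(E)$ be the transfer matrix of a real potential over $q\ge3$ sites,
and let $t\ge1$. Outside a set of energies of measure $C/t$,
\begin{equation}\label{res}
\|(A-1)^{-1}\|\le t\quad\text{and}\quad\|(A+1)^{-1}\|\le t .
\end{equation}
If \eqref{res} holds, then $|\tr A\pm2|\ge t^{-2}$. If in addition
$|\tr A|<2+t^{-2}$, then $|\tr A|\le2-t^{-2}$ and $\|A\|\le5t$.
\end{lemma}

\begin{proof}
Let $h_\pm$ be the operator on $[0,q-1]$ with periodic or antiperiodic
boundary conditions. If $u$ is the solution with
$(u_0,u_{-1})=(A\mp1)^{-1}\xi$, then
$(h_\pm-E)u=\pm\xi_2\delta_0-\xi_1\delta_{q-1}$ and
$u_{-1}=\pm(u_{q-1}-\xi_2)$. So, up to signs and an additive constant, the
entries of $(A\mp1)^{-1}$ are entries of $(h_\pm-E)^{-1}$. These are Cauchy
transforms of measures of total variation at most one, and the weak type
$(1,1)$ inequality gives the first claim. The others follow from
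$\det(A\mp1)=2\mp\tr A$ and $\|X\|=|\det X|\,\|X^{-1}\|$.
\end{proof}

Let $k_0\ge4$, $t\ge2$ and $t_k=t(1+k-k_0)^2$. We say that
$(\theta_*,\omega,E)$ satisfies $D(k_0,t)$ if for every $k\ge k_0$ we have
$q_{k+1}\le t_kq_k$, and $A_{q_k}(\theta_*)$ satisfies \eqref{res} with $t_k$
in place of $t$. For each $\theta_*$ and $k_0$,
\begin{equation}\label{Dmeas}
|\{(\omega,E):D(k_0,t)\text{ fails}\}|\le C/t .
\end{equation}

Call $(\omega,E)$ \emph{regular} if there are $K$ and $\theta_*$ such that
\begin{itemize}
\item[(R1)] $\sup_\theta\|A_n(\theta)\|\le(Kn)^\tau$ for all $n\ge1$;
\item[(R2)] $\sup_\theta\|A_n(\theta+h)-A_n(\theta)\|\le|h|^\delta$ for all
small real $h$ and all $n\le|h|^{-1-\delta}$;
\item[(R3)] $q_{k+1}\le k^3q_k$ and $|\tr A_{q_k}(\theta_*)|\le2-k^{-5}$ for
all large $k$.
\end{itemize}
Theorems~\ref{dich} and \ref{small} are contained in the following statement.

\begin{theorem}\label{detail}
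\begin{enumerate}
\item Every regular pair is reducible, and satisfies
$\sup_\theta|\tr A_{q_k}(\theta)|\le2-k^{-6}$ for large $k$.
\item Almost every pair with $\ly(\omega,E)=0$ is regular.
\item The measure of the set of non-regular pairs in $\T\times[-2,2]$ tends
to zero as $\|f\|_{C^\gamma}\to0$.
\end{enumerate}
\end{theorem}

\section{Uniform upper bounds at zero Lyapunov exponent}\label{upper}
Fix an irrational $\omega$. For $\operatorname{Im}z>0$, let $\zeta(\theta,z)$
and $\tilde\zeta(\theta,z)$ be the ratios $u_0/u_{-1}$ for the solutions of
$H_{\omega,\theta}u=zu$ that decay at $-\infty$ and at $+\infty$. They lie in
the upper and the lower half-plane respectively, and are continuous in
$\theta$. We use two facts from Kotani theory \cite{K,S,DS}; for the form of
the second see \cite{AK}.
\begin{itemize}
\item[(K1)] For a.e.\ $\theta$,
$\tilde\zeta(\theta,E+i0)=\overline{\zeta(\theta,E+i0)}$ for a.e.\
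$E\in Z(\omega)$.
\item[(K2)] For a.e.\ $E\in Z(\omega)$ there is a measurable
$B:\T\to SL_2(\R)$ with $\|B\|\in L^2$ and
$B(\theta+\omega)^{-1}A(\theta)B(\theta)\in SO(2)$ a.e.
\end{itemize}
We need a bound that is uniform in the phase and much better than
subexponential. It comes from the exponential representation of reflectionless
Herglotz functions, a standard tool (see \cite{PR}).

\begin{lemma}\label{subpoly}
If $E$ is a Lebesgue density point of $Z(\omega)$, then
$\sup_\theta\|A_n(\theta)\|=n^{o(1)}$.
\end{lemma}

\begin{proof}
Take $\theta$ as in (K1), and let $O\in SO(2)$ act by M\"obius maps. The
Herglotz function $F=O\cdot\zeta-O\cdot\tilde\zeta$ has argument $\pi/2$
a.e.\ on $Z(\omega)$. Thus $\arg F-\pi/2$ is the Poisson integral of a function
that is bounded by $\pi/2$ and vanishes on $Z(\omega)$. Hence
\[
|(\log F)'(E+iy)|\le\frac12\int_{\R\setminus Z(\omega)}
\frac{dx}{(x-E)^2+y^2}=o(1/y).
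\]
Since $|F(E+i)|\le C$, we get
$\operatorname{Im}(O\cdot\zeta)\le|F(E+iy)|\le y^{-o(1)}$, uniformly in
$\theta$ and $O$. The supremum of the left side over $O$ is $e^{d(i,\zeta)}$,
where $d$ is the hyperbolic distance. So
$e^{d(i,\zeta(\theta,E+iy))}\le y^{-o(1)}$, and by continuity this holds for
every $\theta$.

Take $y=n^{-2}$ and write $\zeta(\theta)=\zeta(\theta,E+iy)$. The real matrix
$A(\theta)$ is a hyperbolic isometry. It sends $\zeta(\theta)$ to
$\zeta(\theta+\omega)-iy$, which is within distance $y^{1-o(1)}$ of
$\zeta(\theta+\omega)$. Therefore
$d(A_n(\theta)\cdot\zeta(\theta),\zeta(\theta+n\omega))\le1$ for large $n$,
and $\|A_n(\theta)\|^2=e^{d(i,A_n(\theta)\cdot i)}\le n^{o(1)}$.
\end{proof}

\section{Perturbations of matrix cocycles}\label{pert}
Let $\ell$ be dyadic and $\lambda=1+\log_2\ell$. For a complex potential
$u=(u_j)_{0\le j<\ell}$, let $\cA_n[u]$ be its transfer matrix over $[0,n)$,
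and put
\[
X_j=\cA_j[u]^{-1}\begin{pmatrix}0&0\\1&0\end{pmatrix}\cA_j[u].
\]
For a second sequence $g$ and an interval $I$, let $S_I=\sum_{j\in I}g_jX_j$.
Let $U_I$ be the product of the matrices $1+g_jX_j$, $j\in I$, with later
factors on the left. Then $\cA_n[u+g]=\cA_n[u]\,U_{[0,n)}$. We measure $g$ by
\[
V(g|u)=\sup\Big(\sum_{I\in\mathcal F}\|S_I\|^2\Big)^{1/2},
\]
the supremum being over families $\mathcal F$ of disjoint intervals. This is a
norm in $g$, with the following properties.
\begin{itemize}
\item[(V1)] $V(1_Ig|u)\le V(g|u)$. Hence
$V(cg|u)\le(|c_0|+\sum_j|c_{j+1}-c_j|)V(g|u)$ for any scalar sequence $c$.
\item[(V2)] If $I$ starts at $s$, then $V(1_Ig|u)$ agrees, up to a factor
$\|\cA_s[u]\|^2$, with the same quantity for the sequences restricted to $I$
and shifted to the origin.
\item[(V3)] $V(g|u)^2\le2\lambda\sum_I\|S_I\|^2$, with the sum over dyadic
intervals. Indeed, any interval is a disjoint union of at most $2\lambda$
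dyadic ones.
\end{itemize}
The next lemma is an elementary relative of Young integration and of the
dyadic method of Christ and Kiselev \cite{CK}.

\begin{lemma}\label{prod}
Suppose that $\lambda V\le1/100$, where $V=V(g|u)$. Then, for $n\le\ell$:
\begin{enumerate}
\item $\|U_{[0,n)}-1\|\le3\lambda V$ and
$\|U_{[0,\ell)}-1-S_{[0,\ell)}\|\le2\lambda V^2$;
\item $V(h|u+g)\le C\lambda V(h|u)$ for every $h$;
\item if $\lambda V(h|u)\le1/100$, replacing $g$ by $g+h$ changes $U_{[0,n)}$
by at most $C\lambda V(h|u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e_r$ be the sum of $\|U_I-1-S_I\|$ over the dyadic intervals of length
$2^r$. Then $e_0=0$. If $I'$ and $I''$ are the two halves of $I$, then
\[
U_I-1=(U_{I'}-1)+(U_{I''}-1)+(U_{I''}-1)(U_{I'}-1).
\]
So $e_{r+1}\le e_r+\frac12(V+e_r)^2$, and by induction $e_r\le2rV^2\le V$.
Thus on each dyadic level
\begin{equation}\label{level}
\Big(\sum_I\|U_I-1\|^2\Big)^{1/2}\le2V .
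\end{equation}
As $[0,n)$ is a union of at most $\lambda$ dyadic intervals, part 1 follows.

The same argument applies to $g+zh$ for complex
$|z|\le(100\lambda V(h|u))^{-1}$, and the Schwarz lemma gives part 3.
Cauchy's estimate and \eqref{level} give
$\sum_I\|\partial_zU_I\|^2\le CV(h|u)^2$ at $z=0$, on each level. Since
$X_j^2=0$, the sum $S_I$ formed from $h$ and the potential $u+g$ equals
\[
U_{[0,s)}^{-1}\,(U_I^{-1}\partial_zU_I)\,U_{[0,s)},
\]
where $s$ is the left end of $I$. Now (V3) gives part 2.
\end{proof}

If $\lambda^2V(g|u)$ is small enough, part 2 with $h=-g$ shows that the roles
of $u$ and $u+g$ can be exchanged.

We also use ordinary telescoping. Suppose two products in $SL_2(\mathbb C)$
consist of $N$ blocks, corresponding blocks differ by at most $\epsilon$, and
the partial products of the first are bounded by $\Lambda$. If
$N\Lambda^2\epsilon\le1$, then
\begin{equation}\label{tele}
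(\text{first product})^{-1}(\text{second product})=1+O(N\Lambda^2\epsilon).
\end{equation}

\section{Averaging in frequency}\label{avg}
In this section $E$ is fixed. For functions $g,v$ on $\T$, let
$V_\ell(g|v;\theta)$ denote $V$ for the sequences $g(\theta+j\omega)$ and
$v(\theta+j\omega)$, $0\le j<\ell$.

\subsection{The analytic case}
\begin{lemma}\label{cancel}
Let $v,g$ be real trigonometric polynomials, with $|g|\le1$ and $\hat g$
supported in $m/2\le|k|\le2m$. Let $\ell\le M\le m^{1-\beta}$ and
$2\le\Lambda\le m$. Let $G$ be the set of $\omega$ such that
$\|A^v_n(\theta+x,\omega+y)\|\le\Lambda$ for all $\theta\in\T$, all
$1\le n\le\ell$, and all complex $|x|\le1/M$, $|y|\le1/(nM)$. Then
\[
\int_G\int_\T\sup_{|x|\le1/m}V_\ell(g|v;\theta+x)^2\,d\theta\,d\omega
\le C\Lambda^C\lambda^2\ell ,
\]
where the supremum is over real $x$ and $C$ depends only on $\beta$.
\end{lemma}

\begin{proof}
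We may assume that $m$ is large. For dyadic $d\le\ell$ put
$S_d(\theta,\omega)=\sum_{j<d}g(\theta+j\omega)X_j(\theta,\omega)$. Choose a
smooth $0\le\chi_d\le1$ that equals one within distance $1/(4dM)$ of $G$,
vanishes beyond distance $1/(2dM)$, and satisfies
$|\chi_d^{(p)}|\le C_p(dM)^p$. Using the Hilbert--Schmidt norm, set
\[
\mathcal J_d=\iint\chi_d(\omega)\|S_d\|_{HS}^2\,d\theta\,d\omega .
\]

Let $D=Nd\le\ell$ with $N$ dyadic and $2\le N\le m^{\beta/2}$. Split $S_D$
into $N$ consecutive sums
\[
T_i=A^v_{id}(\theta)^{-1}S_d(\theta+id\omega,\omega)A^v_{id}(\theta).
\]
We claim that non-adjacent $T_i$ are almost orthogonal. After expanding $g$ in
Fourier series, their inner products are combinations, with bounded
coefficients, of at most $C\ell^2m^2$ integrals
\[
\iint e^{2\pi i(k(\theta+j\omega)-k'(\theta+j'\omega))}
\chi_D(\omega)\tr(X_jX_{j'}^{T})\,d\theta\,d\omega,\qquad|j-j'|\ge d .
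\]
Integrate by parts along $\partial_\omega-j'\partial_\theta$. The derivative
of the phase has modulus $2\pi|k(j-j')|\ge md$. By Cauchy's estimates, the
$p$-th derivative of the amplitude is at most $C_p\Lambda^4(DM)^p$. Each
integral is therefore at most
$C_p\Lambda^4(NM/m)^p\le C_p\Lambda^4m^{-p\beta/2}$. For $p$ large their total
is at most $C$.

The remaining terms are bounded by $3\sum\|T_i\|_{HS}^2$. Since
$\chi_D\le\chi_d$, we obtain
\[
\mathcal J_D\le3N\Lambda^4\mathcal J_d+C .
\]
Now $\mathcal J_1\le1$, and every dyadic $d\le\ell$ is reached from $1$ in at
most $C/\beta$ such steps. Hence $\mathcal J_d\le C\Lambda^Cd$.

For $\omega\in G$ the Fourier coefficients of $X_j$ in $\theta$ are at most
$\Lambda^2e^{-2\pi|k|/M}$. So the part of $S_d$ with frequencies above $3m$
has $C^1$ norm at most $C$, and
$\|\partial_\theta S_d\|_{L^2}\le Cm\|S_d\|_{L^2}+C$. The Sobolev inequality
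on intervals of length $2/m$ gives
\[
\int\sup_{|x|\le1/m}\|S_d(\theta+x,\omega)\|^2d\theta
\le C\int\|S_d(\theta,\omega)\|^2d\theta+C .
\]
Finally, $\|S_I\|\le\Lambda^2\|S_d(\theta+s\omega,\omega)\|$ for
$I=[s,s+d)$. Sum over the dyadic intervals and use (V3).
\end{proof}

\subsection{The H\"older case}
Take a Littlewood--Paley decomposition $f=\sum f_m$ over dyadic $m$. Here
$f_m$ is a real trigonometric polynomial with frequencies in
$m/2\le|k|\le2m$ (in $|k|\le2$ if $m=1$), and $|f_m|\le Cm^{-\gamma}$. Put
$v_M=\sum_{m\le M}f_m$ and
\[
W_\ell(m|v;\theta)=\sum_{r\ge0}(8\pi m)^{-r}V_\ell(f_m^{(r)}|v;\theta),
\qquad
W_\ell^*(m|v;\theta)=\sup_{|x|\le1/m}W_\ell(m|v;\theta+x).
\]
The series converges because $|f_m^{(r)}|\le C(4\pi m)^rm^{-\gamma}$. When
$v=f$ we write $W_\ell(m;\theta)$ and $W^*_\ell(m;\theta)$.

In this subsection, $V(g)$ means $V(g|u)$ with $u_j=f(\theta+j\omega)$. Let
$n\le\ell$, and let $x,y$ be complex with $|x|+n|y|\le\rho\le2/m$. Taylor's
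formula and (V1) give
\begin{equation}\label{taylor}
V\big(1_{j<n}\,[f_m(\theta+x+j(\omega+y))-f_m(\theta+j\omega)]\big)
\le Cm\rho\,W_\ell(m;\theta).
\end{equation}

\begin{proposition}\label{key}
For every sufficiently large $K$ there are sets $\Omega_K(E)\subset\T$, jointly
measurable in $(\omega,E)$, with $|\Omega_K(E)|\le CK^{-\beta}$ and the
following property. Let $\omega\notin\Omega_K(E)$, let $\ell$ be dyadic, put
$L=K\ell$, and assume
\begin{equation}\label{growth}
\sup_\theta\|A_n(\theta)\|\le(Kn)^\tau\qquad(1\le n\le\ell).
\end{equation}
Then for $m\ge L^{1+3\beta}$,
\begin{itemize}
\item[(a)] $\int W^*_\ell(m;\theta)^2d\theta\le\ell\,m^{-2\gamma+4\beta}$;
\item[(b)] $\sup_\theta W_\ell(m;\theta)\le m^{-\sigma/2}$.
\end{itemize}
Moreover, for all $m$, all $\theta$, all $M\ge L$ and all $n\le\ell$,
\begin{itemize}
\item[(c)] $W_\ell(m;\theta)\le CL^{2\tau}(m^{-\sigma/2}+Lm^{-1-\sigma/4})$;
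\item[(d)] $\sum_{m>M}W_\ell(m;\theta)\le CL^{2\tau-\sigma/4}$;
\item[(e)] if $|x|+n|y|\le\rho\le2/M$, then
\[
V\big(1_{j<n}\,[v_M(\theta+x+j(\omega+y))-v_M(\theta+j\omega)]\big)
\le CL^{2\tau}(L^{-\sigma/2}+\rho L).
\]
\end{itemize}
\end{proposition}

\begin{proof}
\emph{The exceptional set.} For dyadic $\ell$, let $G_\ell$ be the set in
Lemma~\ref{cancel} with $M=L^{1+\beta}$, $v=v_M$ and $\Lambda=2L^\tau$. If
$m\ge L^{1+3\beta}$, then $M\le m^{1-\beta}$. That lemma and Minkowski's
inequality in $r$ give
\[
\int_{G_\ell}\int W^*_\ell(m|v_M;\theta)^2\,d\theta\,d\omega
\le C\ell\,m^{-2\gamma+\beta}.
\]
Remove those $\omega\in G_\ell$ for which the inner integral exceeds
$\ell m^{-2\gamma+3\beta}$. Remove also all $\omega$ with
$\operatorname{dist}(s\omega,\Z)<2/m$ for some $1\le s\le\ell$. The removed
measure is at most $Cm^{-\beta}$. Let $\Omega_K(E)$ be the union of these sets
over dyadic $\ell$ and dyadic $m\ge(K\ell)^{1+3\beta}$. Its measure is at most
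$CK^{-\beta}$.

We now argue by induction on $\ell$, assuming (b) for all smaller dyadic
lengths.

\emph{Proof of (c), (d), (e).} Let $\ell'$ be the largest dyadic number below
$\ell$ with $(K\ell')^{1+3\beta}\le m$. If there is none, let $\ell'=1$ and
note that $W_1(m;\theta)\le Cm^{-\gamma}$. In either case
$W_{\ell'}(m;\cdot)\le Cm^{-\sigma/2}$ and $\ell/\ell'\le2+2Lm^{-1+3\beta}$.
Cutting $[0,\ell)$ into blocks of length $\ell'$ and using (V2) gives (c).
Summing (c) gives (d). Summing (c) and \eqref{taylor} over $m\le M$ gives (e).

\emph{Proof of (a).} Take $M=L^{1+\beta}$ and $\rho=2/M$. By (d) and (e), the
potential $v_M(\theta+x+j(\omega+y))$, $j<n$, differs from
$f(\theta+j\omega)$ by at most $CL^{2\tau-\beta}$ in the norm $V$. For large
$K$ this is much smaller than $\lambda^{-2}$. Lemma~\ref{prod} then shows that
$\omega\in G_\ell$, and that
$W_\ell(m;\theta)\le C\lambda W_\ell(m|v_M;\theta)$ for all $\theta$. Since
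$\omega$ was not removed, (a) follows.

\emph{Proof of (b).} The case $\ell=1$ is trivial, so let $\ell\ge2$. For
$0\le s<\ell/2$, (V1) and (V2) give
\[
W_{\ell/2}(m;\theta)\le L^{2\tau}W_\ell(m;\theta-s\omega)
\le L^{2\tau}W_\ell^*(m;\theta')
\]
whenever $\theta'$ is within $1/m$ of $\theta-s\omega$. These $\ell/2$ arcs do
not overlap. As in the large sieve, we integrate over them and use (a):
\[
\frac\ell m\,W_{\ell/2}(m;\theta)^2\le L^{4\tau}\ell\,m^{-2\gamma+4\beta}.
\]
Joining two blocks,
$W_\ell(m;\theta)\le2L^{4\tau}m^{-\sigma+2\beta}\le m^{-\sigma/2}$.
\end{proof}

\begin{corollary}\label{trunc}
Under the same assumptions, let $L^{1+\beta}\le M\le M'$, $n\le\ell$, and let
$x$ be complex with $|x|\le1/M'$. Then for all $\theta$,
\[
\|A_n^{v_M}(\theta)-A_n(\theta)\|\le L^{-\sigma/6},\qquad
\|A_n^{v_M}(\theta+x)-A_n^{v_{M'}}(\theta+x)\|\le L^{-\sigma/6}.
\]
\end{corollary}

\begin{proof}
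The first bound follows from (d) and part 1 of Lemma~\ref{prod}. For the
second, apply part 3 with $g_j=v_M(\theta+x+j\omega)-f(\theta+j\omega)$ and
$h_j=(v_{M'}-v_M)(\theta+x+j\omega)$. By (d), (e) and \eqref{taylor},
$V(g)\le CL^{2\tau-\beta}$ and $V(h)\le CL^{2\tau-\sigma/4}$.
\end{proof}

By the Borel--Cantelli lemma, almost every $(\omega,E)$ satisfies
$\omega\notin\Omega_K(E)$ for all large dyadic $K$.

\section{Reducibility. Proof of Theorem~\ref{detail}}\label{red}
\subsection{Regular pairs}
\begin{proof}[Proof of Theorem~\ref{detail}, part 1]
Let $Q=q_k$ be large. Powers of $k$ are then smaller than $Q^\tau$. Write
$\epsilon$ for any quantity of size $O(Q^{C\tau-\delta})$. By (R2) and (R3),
$A_n(\theta+h)=A_n(\theta)+\epsilon$ for $n\le q_{k+1}$ and $|h|\le2/Q$. The
identity $A_Q(\theta+j\omega)A_j(\theta)=A_j(\theta+a_k)A_Q(\theta)$ and (R1)
give
\begin{equation}\label{almost}
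A_Q(\theta+j\omega)=A_j(\theta)A_Q(\theta)A_j(\theta)^{-1}+\epsilon
\qquad(0\le j\le q_{k+1}).
\end{equation}
With \eqref{cover}, this shows that
$\tr A_Q(\theta)=\tr A_Q(\theta_*)+\epsilon$ for all $\theta$. The trace bound
follows.

Let $z_k(\theta)$ be the fixed point of $A_Q(\theta)$ in the upper half-plane.
On the elliptic matrices that occur here, the fixed point is a Lipschitz
function of the matrix, with constant $Q^{C\tau}$ in the hyperbolic metric. So
$z_k(\theta+h)$ is within $\epsilon$ of $z_k(\theta)$ for $|h|\le2/Q$. By
\eqref{almost}, $z_k(\theta+j\omega)$ is within $\epsilon$ of
$A_j(\theta)\cdot z_k(\theta)$.

Taking $j=q_{k+1}$, we see that $A_{q_{k+1}}(\theta)$ moves $z_k(\theta)$ by
$\epsilon$. This map is a rotation about $z_{k+1}(\theta)$ through an angle at
least $Q^{-\tau}$, so $d(z_k,z_{k+1})=\epsilon$. Thus $z_k$ converges uniformly
to a continuous $z$, with $d(z,z_k)=\epsilon$. Taking $j=1$ gives
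$A(\theta)\cdot z(\theta)=z(\theta+\omega)$.

Let $B(\theta)$ be the upper triangular matrix with positive diagonal that
sends $i$ to $z(\theta)$. Both $A$ and $B$ are homotopic to constants. Hence
$B(\theta+\omega)^{-1}A(\theta)B(\theta)=e^{\varphi(\theta)J}$ with
$\varphi:\T\to\R$ continuous. Let $\varphi_n$ be its Birkhoff sums. Since
$B(\theta+a_k)=B(\theta)+\epsilon$, we have
$2\cos\varphi_Q(\theta)=\tr A_Q(\theta_*)+\epsilon$. By (R3) and continuity,
$\varphi_Q$ has oscillation $\epsilon$, so $\varphi_Q=Q\int\varphi+\epsilon$.

Every $n$ is a sum $\sum b_kq_k$ with $0\le b_k\le q_{k+1}/q_k$. Therefore
$\varphi_n-n\int\varphi$ is uniformly bounded. By the Gottschalk--Hedlund
theorem, $\varphi(\theta)-\int\varphi=\psi(\theta+\omega)-\psi(\theta)$ with
$\psi$ continuous. The required conjugacy is $Be^{\psi J}$.
\end{proof}

\subsection{The local case}
We next show that control near one phase, at one large scale, propagates to
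all scales. Fix $\theta_*$, $k_0$ and $R_0$. For $k\ge k_0$ put
\[
T=q_{k+1},\quad R=R_0\Big(\frac T{q_{k_0+1}}\Big)^{\beta},\quad r=\frac RT,
\quad M=T^{1-\beta},\quad\Phi_n(x)=A_n^{v_M}(\theta_*+x).
\]
Let $I(k)$ be the following statement, in which $1\le n\le T$.
\begin{itemize}
\item[(I1)] $\sup_\theta\|A_n(\theta)\|\le(Kn)^\tau$.
\item[(I2)] $\|A_n(\theta_*)\|\le T^{\tau/10}$.
\item[(I3)] $|\tr A_q(\theta_*)|\le2$ for $q=q_k$ and $q=q_{k+1}$.
\item[(I4)] $\|\Phi_n(0)^{-1}\Phi_n(x)-1\|\le1/2$ for complex $|x|\le r$.
\end{itemize}

\begin{proposition}\label{local}
For every $t$ there is $R_0=R_0(t)$, and for every large $K$ there is
$T_0=T_0(t,K)$, with the following property. If $\omega\notin\Omega_K(E)$,
$q_{k_0+1}\ge T_0$, and $D(k_0,t)$ and $I(k_0)$ hold, then $(\omega,E)$ is
regular.
\end{proposition}

The proof works with two commuting return maps, as in \cite{AK}. One of them
is diagonalized pointwise, as in the ``cheap trick'' of \cite{FK,AFK}.

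\begin{proof}
Take $T_0^\beta\ge R_0$, so that $R\le T^\beta$ and $r\le1/M$. Assume $I(k)$,
and let $k'$ be the least index with $T'=q_{k'+1}\ge R^{1/4}T$. We prove
$I(k')$. Primes will denote quantities at the index $k'$.

Write $X\lesssim Y$, or $X=\tO(Y)$, if $|X|\le(t\log R)^CY$. Such factors are
below any fixed power of $R$ once $R_0$ is large. Since $k'-k_0\le C\log R$, we
have $t_j\lesssim1$ for $j\le k'+1$. Hence $T'\lesssim R^{1/4}T$ and
$2T'\le T^{1+\beta/2}$.

\emph{Step 1: changing the potential.} Cut $[0,2T']$ into at most
$T^{3\beta}$ blocks of dyadic length $\ell$, where
$\frac12T^{1-2\beta}<K\ell\le T^{1-2\beta}$. By (I1), Corollary~\ref{trunc}
applies to each block and its initial segments, with error at most
$T^{-\sigma/7}$. By \eqref{tele}, replacing $v_M$ by $f$ (for real $x$), or by
$v_{M'}$ (for $|x|\le1/M'$), multiplies $\Phi_n(x)$ on the right by
\begin{equation}\label{switch}
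1+O(T^{-\sigma/10})=1+O(R^{-20}).
\end{equation}
This holds as long as the partial products of one of the two cocycles are
bounded by $T^\tau$. By (I2) it applies for $x=0$ and $n\le T$.

\emph{Step 2: the return maps.} Let $\Psi_1=\Phi_{q_k}$,
$\Psi_2=\Phi_{q_{k+1}}$, $a=a_k$ and $b=a_{k+1}$. Then $|b|<|a|$,
$r/(2R)<|a|<r/R$, and
\begin{equation}\label{comm}
\Psi_2(x+a)\Psi_1(x)=\Psi_1(x+b)\Psi_2(x).
\end{equation}
By Lemma~\ref{weak}, (I3), (I4) and Step 1, we have $\|\Psi_i\|\lesssim1$ on
$|x|\le r$ and $2-|\tr\Psi_i(0)|\gtrsim1$. So on a disc of radius $\gtrsim r$
there is an analytic $\Gamma(x)\in SL_2(\mathbb C)$, with
$\|\Gamma\|\lesssim1$, such that $\Gamma^{-1}\Psi_1\Gamma$ is diagonal with
eigenvalues $\gtrsim1$ apart.

Put $r_1=rR^{-1/8}$. We work on $|x|\le2r_1$, where Cauchy's estimates bound
$p$-th derivatives by $\tO(r^{-p})$. Set
\[
\tilde\Psi_1(x)=\Gamma(x+a)^{-1}\Psi_1(x)\Gamma(x),\qquad
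\tilde\Psi_2(x)=\Gamma(x+b)^{-1}\Psi_2(x)\Gamma(x).
\]
By \eqref{comm}, $[\Psi_1(x),\Psi_2(x)]=\tO(1/R)$. Hence both $\tilde\Psi_i$
have off-diagonal entries $\tO(1/R)$. Write their upper left entries as
$e^{\alpha_i(x)}$. Since $\Psi_i(0)$ is elliptic, with the trace bound above,
$\operatorname{Re}\alpha_i(0)=\tO(1/R)$.

The $\tilde\Psi_i$ also satisfy \eqref{comm}. In the upper left entry of that
identity the off-diagonal terms enter quadratically, so
\[
\alpha_2(x+a)-\alpha_2(x)=\alpha_1(x+b)-\alpha_1(x)+\tO(R^{-2}).
\]
Thus $a\alpha_2'-b\alpha_1'=\tO(R^{-2})$. Dividing by $a$ and integrating,
\begin{equation}\label{phase}
\alpha_2(x)-\alpha_2(0)=\frac ba\,(\alpha_1(x)-\alpha_1(0))+\tO(1/R).
\end{equation}

\emph{Step 3: words.} Call $n\le2T'$ a return time if
$n=s_1q_k+s_2q_{k+1}$ with integers $s_i\ge0$, and the displacement
$d=s_1a+s_2b$ satisfies $|d|\le|a|$. Then $s_1+s_2\lesssim R^{1/4}$. Order
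these steps by always choosing, when one remains, a step opposite in sign to
the current displacement. All intermediate displacements then have modulus at
most $|a|$. The same rule, with an unlimited supply of steps, shows that every
$n\le2T'$ equals $n_1+n_2$ with $n_1$ a return time and $0\le n_2<T$. Also
$q_k,\dots,q_{k'+1}$ are return times.

Let $n$ be a return time and $|x|\le r_1$. Then
$\Gamma(x+d)^{-1}\Phi_n(x)\Gamma(x)$ is a product of $s_1+s_2$ factors, each of
the form $\operatorname{diag}(e^{\alpha_i(x)},e^{-\alpha_i(x)})+\tO(1/R)$. By
\eqref{phase},
\[
s_1\alpha_1(x)+s_2\alpha_2(x)=s_1\alpha_1(0)+s_2\alpha_2(0)
+\frac da\,(\alpha_1(x)-\alpha_1(0))+\tO(R^{-3/4}).
\]
Up to $\tO(R^{-1/8})$, this is purely imaginary and independent of $x$. The
same holds for every initial part of the word. By \eqref{tele},
\begin{equation}\label{word}
\Phi_n(x)=\Gamma(0)D_n\Gamma(0)^{-1}+\tO(R^{-1/8}),
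\end{equation}
where $D_n\in SU(2)$ is diagonal and independent of $x$.

For general $n=n_1+n_2$ we have $\Phi_n(x)=\Phi_{n_2}(x+d)\Phi_{n_1}(x)$. By
(I4) and the Schwarz lemma,
$\Phi_{n_2}(x+d)=\Phi_{n_2}(0)(1+O(R^{-1/8}))$. Therefore
\begin{equation}\label{out}
\|\Phi_n(x)\|\lesssim T^{\tau/10},\qquad
\Phi_n(0)^{-1}\Phi_n(x)=1+\tO(R^{-1/8})\qquad(n\le2T',\ |x|\le r_1).
\end{equation}

\emph{Step 4: conclusion.} By \eqref{switch}, the estimates \eqref{word} and
\eqref{out} also hold for $A_n(\theta_*+x)$ when $x$ is real. They hold for
$\Phi'_n(x)$ on $|x|\le r'$ too, because $r'\le\min(r_1,1/M')$.

This gives (I4) at $k'$. It gives (I2) as well, since $T'/T\ge R^{1/4}$.
Equation \eqref{word} and Lemma~\ref{weak} give
$|\tr A_{q_j}(\theta_*)|\le2-t_j^{-2}$ for $k\le j\le k'+1$, and hence (I3).
Finally, by \eqref{cover}, for any $\theta$ there are $j<T$ and $|x|\le2/T$
with
\begin{equation}\label{spread}
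A_n(\theta+h)=A_{n+j}(\theta_*+x+h)\,A_j(\theta_*+x+h)^{-1}
\end{equation}
for all $n$ and $h$. With $h=0$ this gives
$\|A_n(\theta)\|\le(T')^{\tau/5}\le T^\tau$ for $n\le T'$, and hence (I1).

So the induction continues indefinitely, which proves (R1) and (R3). Given a
small $h\ne0$, choose the stage with
$TR^{-1/2}\le|h|^{-1}<T'(R')^{-1/2}$. Then
\[
|h|+2/T\le r_1,\qquad T\le|h|^{-2},\qquad R\ge|h|^{-\beta/2},\qquad
T'\ge|h|^{-1-\beta/4}.
\]
For $n\le T'$, \eqref{out} and \eqref{spread} give
$\|A_n(\theta+h)-A_n(\theta)\|\le T^{\tau/5}R^{-1/9}\le|h|^\delta$. This is
(R2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{detail}, part 3]
Fix $\eta>0$, and restrict to $|E|\le2-\eta$ and $\|f\|_{C^\gamma}\le1$. The
free transfer matrices are bounded by some $C_\eta$. Choose $t$ and $K$ so
that $C/t+CK^{-\beta}<\eta$ and $K^\tau>2C_\eta$. Choose $k_0$ so that, for
every $\omega$, $q_{k_0+1}\ge T_0$ and $q_{k_0+1}^{\tau/10}>2C_\eta$. Outside a
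set of $\omega$ of measure $\eta$, the number $q_{k_0+1}$ is bounded above.

For these $\omega$, take $\theta_*=0$. If $\|f\|_{C^\gamma}$ is small enough,
then (I1), (I2) and (I4) hold at $k_0$ by continuity. The two traces in (I3)
have modulus at most $2+o(1)$, so by Lemma~\ref{weak}, $D(k_0,t)$ implies
(I3). Proposition~\ref{local} and \eqref{Dmeas} show that the non-regular
pairs have measure $O(\eta)$.
\end{proof}

\subsection{The global case}
It remains to find a starting scale when we know only that $\ly=0$. The next
lemma plays the part of the convergence of renormalization in \cite{AK}.

\begin{lemma}\label{start}
For almost every $(\omega,E)$ with $\ly(\omega,E)=0$, almost every $\theta$
and every $R$, the following holds. With $M=T^{1-\beta}$ and
$\Phi_n(x)=A_n^{v_M}(\theta+x)$,
\[
\max_{n\le T}\ \sup_{x\in\mathbb C,\,|x|\le R/T}
\|A_n(\theta)^{-1}\Phi_n(x)-1\|\to0\qquad(T\to\infty).
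\]
\end{lemma}

\begin{proof}
By Lemma~\ref{subpoly} we may fix $K$ such that $\omega\notin\Omega_K(E)$ and
\eqref{growth} holds for all $n$. We may assume (K2). We may also assume that
$|\tr A_{q_k}(\cdot)|$ does not tend to $2$ in measure, since by
Lemma~\ref{weak} and Fubini's theorem this excludes only a null set of
$(\omega,E)$. In this proof constants may depend on $\omega,E,\theta,R$, and
$X_j$ is formed from the potential $f(\theta+j\omega)$.

\emph{Step 1: the mean derivative.} For every interval $I$ with $|I|\ge m$,
\begin{equation}\label{L1}
\Big\|\sum_{j\in I}f_m'(\theta+j\omega)X_j\Big\|
\le Cm^{-\sigma/4}\sum_{j\in I}\|A_j(\theta)\|^2 .
\end{equation}
For bounded $m$ this is trivial. Otherwise, let $\ell$ be the largest dyadic
number with $(K\ell)^{1+3\beta}\le m$, so that $\ell\ge cm^{1-3\beta}$. Cut $I$
into blocks with lengths between $\ell/2$ and $\ell$. By
Proposition~\ref{key}(b), a block starting at $s$ contributes at most
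$Cm^{1-\sigma/2}\|A_s\|^2$. Moreover $\|A_s\|^2\le m^{2\tau}\|A_j\|^2$ for each
$j$ in that block. This proves \eqref{L1}.

Since $\|A_j(\theta)\|\le\|B(\theta+j\omega)\|\,\|B(\theta)\|$, the ergodic
theorem gives, for a.e.\ $\theta$,
\begin{equation}\label{birk}
\sum_{j\in I}\|A_j(\theta)\|^2\le C|I|+o(T)\qquad(I\subset[0,2T]).
\end{equation}
Apply the ergodic theorem also on $\T\times SO(2)$, to the rotation cocycle
in (K2). It shows that $\frac1n\sum_{j<n}f_m'(\theta+j\omega)X_j$ converges
a.e.\ for each $m$. By \eqref{L1} the limits are summable over $m$. Their sum
$Y(\theta)\in sl_2(\R)$ satisfies
$Y(\theta+\omega)=A(\theta)Y(\theta)A(\theta)^{-1}$.

\emph{Step 2: the limit.} We claim that, uniformly for $n\le T$ and
$|x|\le R/T$,
\begin{equation}\label{limit}
A_n(\theta)^{-1}\Phi_n(x)=e^{nxY(\theta)}+o(1).
\end{equation}
Put $N=T^{1/10}$ and write
\[
v_M(\theta+x+j\omega)-f(\theta+j\omega)=xv_N'(\theta+j\omega)+h_j .
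\]
Work at the dyadic length in $[T,2T)$. Then $V(h)\le CT^{2\tau-\beta}$. For
$m>M$ this follows from Proposition~\ref{key}(c), and for $N<m\le M$ from (c)
and \eqref{taylor}. For $m\le N$ the Taylor remainder is $O(N^2T^{-2})$ at each
site.

Cut time into $O(T^{\beta/2})$ blocks $I$ of a dyadic length comparable to
$T^{1-\beta/2}$. By (c) and (V2), the whole perturbation restricted to one
block has $V\le T^{C\tau-\beta/2}$. By Lemma~\ref{prod}, incomplete blocks are
negligible, and
\[
U_I=1+xY_I+e_I,\qquad Y_I=\sum_{j\in I}v_N'(\theta+j\omega)X_j,\qquad
\sum_I\|e_I\|\le T^{C\tau-\beta/2}+CT^{\beta/4}V(h)\to0 .
\]
By Step 1, the sum of the $Y_I$ up to time $n$ is $nY(\theta)+o(T)$. Now
collect the blocks into $p$ consecutive groups of nearly equal length. By
\eqref{L1} and \eqref{birk}, $\sum\|xY_I\|\le C/p+o(1)$ within each group. So
the product over a group is $1+(T/p)xY(\theta)+O(p^{-2})+o(1)$. Letting
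$T\to\infty$ and then $p\to\infty$ proves \eqref{limit}.

\emph{Step 3: $Y=0$.} Write $B^{-1}YB=cJ+Y_0$ with $Y_0$ symmetric. The
functions $c$ and $\|Y_0\|$ are invariant, hence constant a.e. Since
$a_k\to0$, the translates $B(\cdot+a_k)$ and $Y_0(\cdot+a_k)$ converge in
measure to $B$ and $Y_0$. If $Y_0\ne0$, the rotation
$B(\theta+a_k)^{-1}A_{q_k}(\theta)B(\theta)$ asymptotically commutes with
$Y_0(\theta)$, so it approaches $\{\pm1\}$ in measure. Then
$|\tr A_{q_k}|\to2$ in measure, which we have excluded. Thus $Y_0=0$.

Choose a typical $\theta$ and a subsequence along which $B(\theta+a_k)$ and
$B(\theta+a_{k+1})$ tend to $B(\theta)$. Take $T=q_{k+1}$. The map $A^{v_M}$ is
homotopic to a constant, so it has a periodic lift to the universal cover of
$SL_2(\R)$, and \eqref{comm} holds in the cover. After conjugation by
$B(\theta)$, the matrices $\Phi_{q_k}(0)$ and $\Phi_{q_{k+1}}(0)$ are within
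$o(1)$ of rotations. Lifts of rotations form a commutative group isomorphic to
$\R$. Hence \eqref{comm} at $x=0$, together with \eqref{limit} along the real
segment $|x|\le1/T$, gives
\[
c\,q_{k+1}a_k-c\,q_ka_{k+1}=o(1).
\]
The left side is $\pm c$. So $c=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{detail}, part 2]
Fix $t$, and take $(\omega,E)$ and $K$ as in the preceding proof. Consider
$I(k)$ with $k_0=k$ and $R_0=R_0(t)$. For large $k$, (I1) and (I2) hold by
Lemma~\ref{subpoly}. By Lemma~\ref{start}, (I4) holds for all $\theta_*$
outside a set of measure $o(1)$. By (K2), $(|\tr A_{q_k}|-2)_+\to0$ in measure.
So by Lemma~\ref{weak}, $D(k,t)$ implies (I3) outside a set of measure $o(1)$.

If $(\omega,E)$ is not regular, Proposition~\ref{local} therefore forces
$|\{\theta_*:D(k,t)\text{ holds}\}|\to0$. By \eqref{Dmeas} and Fatou's lemma,
such pairs have measure at most $C/t$. Let $t\to\infty$.
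\end{proof}

\section{Convergence of the spectra. Proof of Theorem~\ref{main}}\label{conv}
Write $Q=q_k$ and $\omega'=p_k/q_k$, so that $|\omega'-\omega|\le Q^{-2}$.
Recall that $E\in S(\omega',\theta)$ if and only if
$|\tr A_Q(\theta,\omega')|\le2$, and that this trace is $1/Q$-periodic in
$\theta$.

\emph{Zero exponent.} By Theorem~\ref{detail}, we may assume that
$(\omega,E)$ is regular and that $\omega\notin\Omega_K(E)$ for a $K$ as in
(R1). The matrices $A_n(\theta)$ are then uniformly bounded. Constants may now
depend on $(\omega,E)$, and $k$ is large.

Put $\nu=\delta/2$ and $M=Q^{1+\nu}$, and let $\ell$ be the largest dyadic
number not exceeding $Q^{1-\nu}$. Apply Proposition~\ref{key}(d),(e) with
$\rho=1/M$. For every $\theta$, the sequences $u_j=f(\theta+j\omega)$ and
$u'_j=v_M(\theta+j\omega')$, $j<\ell$, satisfy
\begin{equation}\label{low}
V(u'-u|u)\le CQ^{2\tau-2\nu}.
\end{equation}

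For $m>M$, let $d_m$ be the largest dyadic number not exceeding
$Q^{2-6\beta}/m$, and let $d_m=1$ if there is none. Then $d_m\le\ell$ and
$m\ge(Kd_m)^{1+3\beta}$. Define
\[
F_m(\theta)=\sum_{s\in d_m\Z,\ 0\le s<Q+\ell}W_{d_m}(m;\theta+s\omega'),
\qquad F=\sum_{m>M}F_m .
\]
We claim that
\begin{equation}\label{claim}
F(\theta)\le Q^{-\beta}\quad\Longrightarrow\quad E\in S(\omega',\theta).
\end{equation}
Cut $[0,Q)$ into $O(Q^\nu)$ blocks of length $\ell$, and let
$\theta_s=\theta+s\omega'$ be the initial phase of one of them. To estimate the
contribution of $f_m$, subdivide this block into pieces of length $d_m$. On
each piece use \eqref{taylor}, and then \eqref{low} with part 2 of
Lemma~\ref{prod}. Adding the pieces by (V2), we find that the tail
$(f-v_M)(\theta_s+j\omega')$ has norm $V\le C\lambda F(\theta)$ relative to the
potential $v_M(\theta_s+j\omega')$. Part 1 of Lemma~\ref{prod} and \eqref{low}
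now give
\[
\|A_n(\theta_s,\omega')-A_n(\theta_s,\omega)\|\le Q^{3\tau-2\nu}
\qquad(n\le\ell).
\]
By (R2), replacing $\theta_s$ by $\theta+s\omega$ in the second matrix changes
it by at most $Q^{-2\nu}$. So \eqref{tele} gives
$A_Q(\theta,\omega')=A_Q(\theta,\omega)+O(Q^{-\nu/2})$. Since
$|\tr A_Q(\theta,\omega)|\le2-k^{-6}$, the claim follows.

By Proposition~\ref{key}(a),
\[
\|F_m\|_{L^2}\le CQ\,d_m^{-1/2}m^{-\gamma+2\beta}
\le CQ^{3\beta}m^{-\sigma+2\beta}.
\]
Hence $\|F\|_{L^2}\le CQ^{5\beta-\sigma}$, and $F\le Q^{-\beta}$ outside a set
of measure $Q^{-\sigma}$. By the Borel--Cantelli lemma and Fubini's theorem,
\begin{equation}\label{inf}
Z(\omega)\subset\liminf_kS(p_k/q_k,\theta)
\end{equation}
up to a null set, for almost every $(\omega,\theta)$.

Now let $\gamma>2/3$. An interval of length $2/Q$ is covered by $O(m/Q)$
intervals of length $2/m$. So Proposition~\ref{key}(a) also gives
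\[
\Big\|\sup_{|x|\le1/Q}F_m(\cdot+x)\Big\|_{L^2}
\le C(m/Q)^{1/2}Q^{3\beta}m^{-\sigma+2\beta}.
\]
Use this for $m\le Q^{3/2}$, and the trivial bound $F_m\le CQm^{-\gamma}$ for
larger $m$. The result is
\[
\Big\|\sup_{|x|\le1/Q}F(\cdot+x)\Big\|_{L^2}
\le CQ^{1-3\gamma/2+6\beta}\le CQ^{-24\beta}.
\]
Thus $F\le Q^{-\beta}$ on some arc of length $1/Q$. By \eqref{claim} and
periodicity, $E\in S_-(\omega')$. So, up to a null set,
\begin{equation}\label{inf2}
Z(\omega)\subset\liminf_kS_-(p_k/q_k)
\end{equation}
for almost every $\omega$.

\emph{Positive exponent.} Here we use a known type of bound
(cf.\ \cite{DS,L,LS}). Inside the bands of $H_{\omega',\theta}$, let $u$ be a
Floquet solution with $|\operatorname{Im}u_0\bar u_{-1}|=1$. The spectral
density at the site $j$ is $|u_j|^2/2\pi$, and
\[
2\|A_n(\theta,\omega')\|\le|u_n|^2+|u_{n-1}|^2+|u_0|^2+|u_{-1}|^2 .
\]
Therefore $\int_{S(\omega',\theta)}\|A_n(\theta,\omega')\|\,dE\le4\pi$ for
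every $n$.

Take $n=\lfloor\sqrt k\rfloor$. By Borel--Cantelli, for each $\theta$ and
almost every $E$, there are only finitely many $k$ with
$E\in S(\omega',\theta)$ and $\|A_n(\theta,\omega')\|\ge k^2$. On the other
hand, $\|A_n(\theta,\omega')-A_n(\theta,\omega)\|\le C^nQ^{-2\gamma}\to0$. For
almost every $(\theta,E)$ with $\ly>0$, we also have
$\|A_n(\theta,\omega)\|\ge e^{n\ly/2}$ for large $n$. Hence, for almost every
$\theta$ and up to a null set,
\[
\limsup_kS_-(p_k/q_k)\subset\limsup_kS(p_k/q_k,\theta)\subset Z(\omega).
\]
With \eqref{inf} and \eqref{inf2}, this proves parts 2 and 3.

Finally, \cite[Theorem 2.2]{JM} states that for $f\in C^\gamma$ with
$\gamma>1/2$ and Diophantine $\omega$,
\[
S(p_k/q_k)\cap\{\ly>0\}\to S(\omega)\cap\{\ly>0\}.
\]
On the complementary set $Z(\omega)\subset S(\omega)$, convergence follows
from \eqref{inf}. This proves part 1. \qed

\end{document}
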